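\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}

\title{On Shortest Sums of Distinct Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A positive integer $m$ is \emph{practical} if every integer $1\le N\le m$ is a sum of distinct divisors of $m$. For such $m$, let $h(m)$ be the number of divisors needed for the worst $N$. How small can $h(m)$ be? Erd\H{o}s asked whether it is infinitely often bounded by a power of $\log\log m$, and he asked for the order of $h(n!)$.

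In this work, we determine both quantities up to constant factors. We construct infinitely many practical numbers with $h(m)=O(\log\log m\cdot\log\log\log m)$. This matches a counting lower bound valid for all practical numbers, so it is the minimal order of $h$. We also prove that $h(n!)=\Theta((\log n)^2)$.

Both upper bounds rest on a covering theorem, proved by an entropy argument. It says that an optimally short sum of smooth numbers can satisfy almost all of a given system of congruences, even for worst-case right-hand sides.
\end{abstract}

\section{Introduction}

Practical numbers are the integers whose divisors generate every smaller integer by addition. We study how short these sums can be.

\begin{definition}
A positive integer $m$ is \emph{practical} if every integer $1\le N\le m$ is a sum of distinct divisors of $m$. In that case, $h(m)$ is the least $k$ such that at most $k$ divisors suffice for every such $N$.
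\end{definition}

Dividing by $m$, we see that $h(m)$ is the worst-case length of an Egyptian fraction for $N/m$ when all denominators must divide $m$. If $\tau(m)$ is the number of divisors of $m$, then counting gives
\begin{equation}\label{eq:count}
h(m)\ge \frac{\log m}{\log(\tau(m)+1)}.
\end{equation}
The right side is always $\Omega(\log\log m)$. For $m=n!$ it has order $(\log n)^2$, since $\log\tau(n!)\asymp n/\log n$~\cite{EGIP96}. Erd\H{o}s proved that $h(n!)\le n$, and asked how close to the truth \eqref{eq:count} is.

\begin{question}[{Erd\H{o}s; see \cite[pp.~37--38]{EG80} and \cite{Blo}}]\label{q:main}
How small can $h(m)$ be? In particular, is $h(m)\le(\log\log m)^{O(1)}$ for infinitely many practical $m$? What is the order of $h(n!)$, and is it at most $(\log n)^{O(1)}$?
\end{question}

\paragraph{Our contributions.}
\begin{itemize}
\item We answer the first part of Question~\ref{q:main} in sharp form, by constructing practical numbers for which $h$ is as small as possible up to a constant factor.
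\item We answer the second part in sharp form, by showing that \eqref{eq:count} is tight up to a constant factor for factorials.
\item To do so, we prove a covering theorem for short sums of smooth numbers (Theorem~\ref{thm:cover}). It needs no information about primes in residue classes. The only input about primes in this paper is the prime number theorem.
\end{itemize}

\subsection{Main Results}

Our first result gives the minimal order of $h$.

\begin{theorem}[Minimal order]\label{thm:min}
There are absolute constants $c,C>0$ such that the following hold.
\begin{enumerate}
\item Infinitely many practical numbers $m$ satisfy $h(m)\le C\log\log m\cdot\log\log\log m$.
\item Every sufficiently large practical number $m$ satisfies $h(m)\ge c\log\log m\cdot\log\log\log m$.
\end{enumerate}
\end{theorem}

The new part is the upper bound. The lower bound is a refinement of \eqref{eq:count} by a known device (see Section~\ref{sec:related}), and we include its proof for completeness. Our second result treats factorials.

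\begin{theorem}[Factorials]\label{thm:fact}
As $n\to\infty$, we have $h(n!)\asymp(\log n)^2$.
\end{theorem}

\subsection{Technical Overview}

The basic step is to subtract a few divisors from $N$ so that the result has a large factor $W\mid m$, and to continue with the quotient and with $m/W$. A squarefree $y$-smooth number of size $e^L$ carries about $(L/\log y)\log(2y/L)$ bits of information. Thus the best we can hope for is to obtain $\log W\asymp L$ with
\begin{equation}\label{eq:rho}
\rho(y,L):=\frac{\log y}{\log(2y/L)}
\end{equation}
summands, up to a constant factor. To get sharp theorems we must achieve exactly this rate.

\subsubsection{Satisfying most congruences}
We regard the residues of an integer modulo many coprime moduli as the symbols of a codeword. An integer in $[1,e^L]$ is determined by \emph{any} set of symbols whose moduli have product at least $e^L$. So we can direct all the entropy of a random smooth number to the symbols where it is still needed, by multiplying it by the moduli of the other symbols. A greedy choice of this kind, followed by hashing, gives a sum of $O(\rho)$ terms with almost full entropy (Section~\ref{sec:entropy}).

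We do not try to remove the remaining entropy deficit. Instead, a coupling argument matches any target on \emph{most} symbols (Section~\ref{sec:cover}). The symbols that fail may depend on the target. This is harmless, because we simply leave them out of $W$.

\subsubsection{The leading digits}
If $m$ is a fixed power of the product of the primes up to $y$, then repeating the basic step costs $O(\log y)$ summands for each halving of $\log m$. This adds up to $(\log y)^2$, which is too much for Theorem~\ref{thm:min}. The waste occurs in the leading digits of $N/m$: by the time we reach them, most primes have been divided out.

We therefore remove the leading digits first, by approximation in $\mathbb R$ with denominators built from an additional set of random primes (Section~\ref{sec:leading}). The $i$-th scale from the end costs $O((\log y)/i)$ summands, and the resulting harmonic sum is the factor $\log\log\log m$. Only $O(\log\log y)$ halvings are then left for the basic step.

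\subsubsection{Prime powers}
Most of $\log n!$ comes from high prime powers. Modulo a prime power, our argument loses control of a small fraction of the lowest digits. Repairing these digits separately at each step would cost an unbounded factor. However, the residue that they must take does not depend on the target. So we can make the repairs for many steps at once, by a single recursive call on a much shorter integer (Section~\ref{sec:fact}).

\subsection{Related Work}\label{sec:related}

\subsubsection{Small values of $h$}
Vose~\cite{Vos85} showed that $h(m)=O(\sqrt{\log m})$ for infinitely many $m$. We also recall informal announcements from 2026, by Price and by van Doorn in the discussion of~\cite{Blo}, of the bound $O((\log\log m)^2)$, obtained by covering residue classes with short sums of divisors. We have not checked these and do not use them. Theorem~\ref{thm:min} improves on that bound as well.

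The lower bound in Theorem~\ref{thm:min} comes from sorting the summands into ranges by size and fixing the number in each range. This device appears in work of Campbell on the same problem~\cite[Lemma 2]{Cam26}, and we claim no novelty for that half of the theorem.

\subsubsection{Factorials}
Tenenbaum and Yokota~\cite{TY90} proved $h(n!)\le n/(\log n)^{1/2-o(1)}$. Hughes~\cite{Hug26} improved this to $(2\log2+o(1))n/\log n$ using the divisor gap estimate of Berend and Harmse~\cite{BH93}, and recorded the lower bound of order $(\log n)^2$. We also recall an informal announcement of the bound $n^{o(1)}$. The cited upper bounds use the greedy algorithm, so they depend on gaps between consecutive divisors. Ours does not need any nontrivial gap estimate.

\subsubsection{Egyptian fractions}
When the denominators are unrestricted, every fraction $a/b\in(0,1)$ is a sum of $O(\log\log b)$ distinct unit fractions~\cite{OAI26,BvD26}. Theorem~\ref{thm:min} shows that, for the best values of $b$, requiring the denominators to divide $b$ raises this worst-case bound by a factor of order exactly $\log\log\log b$. Removing factors from a denominator by solving congruences is a standard method in this area; see for example~\cite{Mar00,Cro01}.

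\subsubsection{Entropy methods}
Bounding the entropy of a sum one symbol at a time is analogous to the local entropy averages of Hochman and Shmerkin~\cite{HS12}. Our two local estimates are variants of the leftover hash lemma~\cite{ILL89} and of the inner product extractor~\cite{CG88}. The symbol-by-symbol coupling is Marton's~\cite{Mar86}. We prove the forms that we need.

\subsection{Discussion and Open Problems}

The numbers in Theorem~\ref{thm:min} involve random primes. It is natural to ask for an explicit extremal sequence.

\begin{question}
Is $h(\operatorname{lcm}(1,\dots,n))\asymp\log n\cdot\log\log n$?
\end{question}

Our arguments lose large constant factors, so they also leave the following open.

\begin{question}
Is $h(n!)$ asymptotic to the counting bound $\log n!/\log\tau(n!)$?
\end{question}

\section{Preliminaries}

\subsection{Sums of Divisors}

Let $\Sigma_s(Q)$ be the set of sums of at most $s$ positive divisors of $Q$, \emph{with repetitions allowed}. It contains $0$. Let $h^*(Q)$ be the least $s$ with $\{0,\dots,Q-1\}\subseteq\Sigma_s(Q)$. Repetitions are cheap to remove.

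\begin{lemma}\label{lem:distinct}
If $t\ge1$ and $2^t\ge h^*(Q)$, then $2^tQ$ is practical and $h(2^tQ)\le h^*(Q)+t$.
\end{lemma}
\begin{proof}
Write $Q=2^aQ'$ with $Q'$ odd. Any $N<2^tQ$ is a sum of at most $h^*(Q)$ divisors of $Q$ and at most $t$ numbers of the form $2^iQ$. Grouping these by their odd part gives $N=\sum_{d\mid Q'}c_dd$. For $d\ne Q'$ we have $c_d\le 2^ah^*(Q)\le2^{a+t}$, and also $c_{Q'}\le N/Q'<2^{a+t}$. Expanding each $c_d$ in binary writes $N$ as a sum of distinct divisors of $2^tQ$. The number of terms does not increase, since a sum of $k$ powers of two has at most $k$ nonzero binary digits.
\end{proof}

We put
\[
P(y):=\prod_{p\le y}p\qquad\text{and}\qquad R(y):=P(y)^{13}.
\]
By the prime number theorem $\log P(y)\sim y$, so $12y\le\log R(y)\le14y$ for large $y$.

The \emph{depth} of an integer $0\le N\le Q$ in $Q$ is $\log(Q/N)$, taken to be $\infty$ if $N=0$. Once the depth exceeds $\log Q$, we have $N=0$. Whenever we speak of raising the depth by a subtraction, the result is required to be nonnegative.

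\begin{lemma}\label{lem:depth}
Let $0\le N\le Q$.
\begin{enumerate}
\item If $P(y)\mid Q$ and $N$ has depth at most $\log P(y)$, then subtracting one divisor of $Q$ can raise the depth by at least $\log 2$.
\item Suppose that $M\mid Q$, that every integer in $[0,e^w]$ lies in $\Sigma_s(M)$, and that all prime factors of $Q$ are at most $e^{w/2}$. If $N$ has depth at least $\log M$, then subtracting an element of $\Sigma_s(Q)$ can raise the depth by at least $w/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Bertrand's postulate and induction, consecutive divisors of $P(y)$ have ratio at most $2$. For (1), choose $d\mid P(y)$ with $Q/N\le d\le 2Q/N$ and subtract $Q/d$.

For (2), if $N\le e^w$ we subtract $N$. Otherwise $1<Ne^{-w}\le Q/M$. Multiplying the prime factors of $Q/M$ one at a time, we find $d\mid Q/M$ with $Ne^{-w}\le d\le Ne^{-w/2}$. Then $\lfloor N/d\rfloor\in\Sigma_s(M)$, so $d\lfloor N/d\rfloor\in\Sigma_s(Q)$. Subtracting it leaves less than $d$.
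\end{proof}

\subsection{Fourier Analysis}

Let $e(x):=\exp(2\pi ix)$ and $\widehat\mu(\xi):=\int e(-\xi x)\,d\mu(x)$. We use a special case of the double large sieve, and a classical minorant of Selberg whose transform can be checked by direct integration.

\begin{fact}[{\cite[Lemma 2.4]{BI86}}]\label{fact:dls}
Let $|\xi|\ge1$, and let $X,X'$ be independent, finitely supported random variables in $[0,1]$. If each of them gives probability at most $\beta$ to every closed interval of length $1/|\xi|$, then $|\E\, e(\xi XX')|\lesssim\beta|\xi|^{1/2}$.
\end{fact}

\begin{fact}\label{fact:selberg}
The function $\varphi(x):=\sin^2(\pi x)/(\pi^2x^2(1-x^2))$ is nonpositive for $|x|\ge1$. Its Fourier transform equals $1-|\xi|+\sin(2\pi|\xi|)/(2\pi)$ on $[-1,1]$ and vanishes elsewhere. In particular, $\int\varphi=1$ and $|\widehat\varphi|\le1$.
\end{fact}

\subsection{Notation and Conventions}

Logarithms are natural unless a base is shown, and $p$ always denotes a prime. We write $f\lesssim g$ for $f=O(g)$, with subscripts indicating dependence of the constant on parameters. The \emph{weight} of a set of pairwise coprime integers is the logarithm of their product. We write $H$ for Shannon entropy, and we use the chain rule and the fact that conditioning does not increase entropy.

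\section{Satisfying Most Congruences}

In this section we prove the covering theorem. Recall $\rho(y,L)$ from \eqref{eq:rho}.

\subsection{Raising the Entropy}\label{sec:entropy}

We first build a short sum of smooth numbers whose entropy is almost as large as its size allows.

\begin{proposition}\label{prop:entropy}
Let $\eta\in(0,1)$, let $y$ be sufficiently large in terms of $\eta$, and let $\sqrt y\le L\le y$. There are $s\lesssim_\eta\rho(y,L)$ and a random variable $Y$ with values in $\Sigma_s(P(y)^3)\cap[1,e^L]$ such that $H(Y)\ge(1-\eta)L$.
\end{proposition}
\begin{proof}
Put $\varepsilon:=\eta/5$ and $k:=\lfloor\varepsilon L/\log y\rfloor$. Let $X$ be the product of a uniformly random set of $k$ primes up to $y$. Then $1\le X\le e^{\varepsilon L}$ and
\begin{equation}\label{eq:HX}
H(X)=\log\binom{\pi(y)}{k}\ge k\log\frac{2y}{L}\ge\frac{\varepsilon L}{2\rho(y,L)}.
\end{equation}
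Let $\mathcal P$ be the set of primes in $(\sqrt L,(1-2\varepsilon)L]$. Its weight is $(1-2\varepsilon+o(1))L$.

\medskip\noindent\textbf{Step 1: distributing the entropy.}
Let $U\subseteq\mathcal P$ have weight greater than $\varepsilon L$. For $p\in U$, let $I^U_p$ be minus the logarithm of the conditional probability of the observed value of $X\bmod p$, given the residues of $X$ modulo the smaller primes of $U$. This is a function of $X$. Set $I_p^U:=0$ for $p\in\mathcal P\setminus U$. The residues modulo the primes of $U$ determine $X$, so $\sum_p\E I_p^U=H(X)$.

Put $J_p^U:=\min(I_p^U,2\log p)$. There are only $p$ residues, so $\PP(I_p^U>2\log p+z)\le e^{-z}/p$ for $z\ge0$. Hence $\E(I_p^U-J_p^U)\le1/p$. Since $\sum_{p\in\mathcal P}1/p=O(1)$, we get
\begin{equation}\label{eq:gain}
\sum_{p\in U}\E J_p^U\ge H(X)/2 .
\end{equation}
Define $U_1,U_2,\dots$ recursively by
\[
U_i:=\Big\{p\in\mathcal P:\ \sum_{i'<i}\E J_p^{U_{i'}}<2\log(1/\varepsilon)\log p\Big\},
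\]
and stop at the first $s$ for which $U_{s+1}$ has weight at most $\varepsilon L$. The sum attached to a prime $p$ grows by at most $2\log p$ in each round, and stops growing once $p$ has left the set. So it never exceeds $(2\log(1/\varepsilon)+2)\log p$. By \eqref{eq:HX} and \eqref{eq:gain}, the process stops with $s\lesssim_\varepsilon L/H(X)\lesssim_\varepsilon\rho(y,L)$.

\medskip\noindent\textbf{Step 2: hashing.}
Let $X_1,\dots,X_s$ be copies of $X$, and let $\lambda_1,\dots,\lambda_s$ be uniform squarefree integers in $[1,y]$, all independent. Define
\[
Y:=\sum_{i=1}^s\lambda_iW_iX_i\qquad\text{where}\qquad W_i:=\prod_{p\in\mathcal P\setminus U_i}p .
\]
Each summand divides $P(y)^3$, and $Y\le sy\,e^{(1-\varepsilon+o(1))L}\le e^L$.

For $p\in\mathcal P$, let $\mathcal F_p$ record $X_i\bmod p'$ for all $i$ and all $p'\in U_i$ with $p'<p$. Together with $\lambda$, this determines $Y$ modulo all smaller primes of $\mathcal P$. By the chain rule,
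\begin{equation}\label{eq:chain}
H(Y\mid\lambda)\ge\sum_{p\in\mathcal P}H(Y\bmod p\mid\lambda,\mathcal F_p).
\end{equation}

Fix $p$, and let $\nu$ be the conditional law of $Z:=(X_i\bmod p)_{i:\,p\in U_i}$ given $\mathcal F_p$. By independence, $-\log\nu(Z)=I$, where $I:=\sum_iI_p^{U_i}(X_i)$. We have $Y\bmod p=\phi_\lambda(Z)$ for the linear form $\phi_\lambda$ with coefficients $\lambda_iW_i$. Here $W_i$ is invertible modulo $p$ when $p\in U_i$, and $\lambda_i$ lies in any given class modulo $p$ with probability at most $4/p$. Therefore $\PP_\lambda(\phi_\lambda(z)=\phi_\lambda(z'))\le4/p$ whenever $z\ne z'$. Jensen's inequality in $\lambda$ gives
\begin{align*}
H(Y\bmod p\mid\lambda,\mathcal F_p)&=\E\big[-\log\nu\{z:\phi_\lambda(z)=\phi_\lambda(Z)\}\big]\\
&\ge\E\big[-\log(e^{-I}+4/p)\big]\ge\E\min(I,\log p)-\log5 .
\end{align*}

The variables $x_i:=J_p^{U_i}(X_i)/(2\log p)$ are independent and lie in $[0,1]$. If $p\notin U_{s+1}$, then $\sum_i\E x_i\ge\log(1/\varepsilon)$, and so
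\[
\frac{\E\min(I,\log p)}{\log p}\ge\E\min\Big(\sum_ix_i,1\Big)\ge1-\prod_i(1-\E x_i)\ge1-\varepsilon .
\]
These primes have weight at least $(1-3\varepsilon-o(1))L$, and $|\mathcal P|=o(L)$. Hence \eqref{eq:chain} gives $H(Y\mid\lambda)\ge(1-5\varepsilon)L$. We fix a value of $\lambda$ attaining this bound.
\end{proof}

\subsection{A Single Prime Power}

Let $\nu$ be a probability measure on $\Z/p^E\Z$. Call a point $z$ \emph{heavy} for $\nu$ if, for some $1\le v\le E$, the class of $z$ modulo $p^v$ has measure greater than $p^{-7v/8}$. If heavy points are rare, then a random linear combination is almost uniform.

\begin{lemma}\label{lem:local}
Let $Z_1,\dots,Z_{24}$ be independent random variables in $\Z/p^E\Z$, and let $\beta_i$ be the probability that $Z_i$ is heavy for its own law. Let $\lambda_1,\dots,\lambda_{24}$ be independent random integers, independent of the $Z_i$, such that
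\begin{equation}\label{eq:spread}
\PP(\lambda_i\equiv a\bmod p^v)\le p^{-v/4}\qquad\text{for all $a$ and all }1\le v\le E .
\end{equation}
Then the total variation distance between the law of $\sum_i\lambda_iZ_i$ given $\lambda$ and the uniform law has expectation at most $\sum_i\beta_i+1/p$.
\end{lemma}
\begin{proof}
Let $\nu_i$ be the law of $Z_i$ restricted to the points that are not heavy. It has mass $1-\beta_i$, and it gives measure at most $p^{-7v/8}$ to each class modulo $p^v$. If $p\nmid a$, then \eqref{eq:spread} and Parseval's identity give
\[
\E\,|\widehat{\nu_i}(\lambda_ia/p^v)|^2\le p^{-v/4}\sum_{b\bmod p^v}|\widehat{\nu_i}(b/p^v)|^2\le p^{-v/4}\cdot p^v\cdot p^{-7v/8}=p^{-v/8}.
\]
Let $\nu$ be the image of $\nu_1\times\dots\times\nu_{24}$ under $z\mapsto\sum_i\lambda_iz_i$. The sum of $|\widehat\nu|^2$ over the nontrivial characters has expectation at most $\sum_{v\ge1}p^vp^{-3v}\le2/p^2$. By Cauchy--Schwarz, the expected $\ell^1$ distance from $\nu$ to the uniform measure of the same mass is at most $2/p$. The mass missing from $\nu$ is at most $\sum_i\beta_i$, and the lemma follows.
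\end{proof}

\subsection{The Covering Theorem}\label{sec:cover}

We now combine the last two results. Theorem~\ref{thm:min} needs only the case $D=1$ below.

\begin{theorem}[Covering theorem]\label{thm:cover}
Let $\varepsilon\in(0,1)$, and let $y$ be sufficiently large in terms of $\varepsilon$. Let $q=\prod_{j\ge1} q_j$, where $q_j=p_j^D$ for distinct primes $p_j>\sqrt y$ and an integer $D\ge1$. Put $L:=\log q$, and suppose that $\sqrt y\le L\le y$ and that $\log q_j\le y^{1/5}$ for all $j$.

Then there are $s\lesssim_\varepsilon\rho(y,L)$, a divisor $q_0$ of $q$ with $\log q_0\le\varepsilon L$, and an integer $r$, with the following property. For every integer $N\equiv r\pmod{q_0}$, there is $S\in\Sigma_s(P(y)^4)$ with
\[
S\le e^{2L}\qquad\text{and}\qquad\log\gcd(N-S,q)\ge(1-\varepsilon)L .
\]
If $D=1$, then $q_0=1$.
\end{theorem}
\begin{proof}
Put $\gamma:=\varepsilon/100$ and $\eta:=\gamma^2\varepsilon/16$, and take $Y$ from Proposition~\ref{prop:entropy}. Since $1\le Y\le q$, it is determined by its residue modulo $q$.

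\medskip\noindent\textbf{Step 1: random starting digits.}
Let $T:=\lceil\varepsilon D\rceil$. Choose $t_j$ independently and uniformly from $\{0,\dots,T-1\}$, and put $q_0:=\prod_jp_j^{t_j}$. Then $\log q_0\le\varepsilon L$, and $q_0=1$ if $D=1$. We reveal $Y\bmod q_0$ first, and then the remaining digits of $Y$ modulo $q_1,q_2,\dots$ in order. To this end, let $m_j:=\prod_{1\le i<j}q_i\prod_{i>j}p_i^{t_i}$. With $Y'$ an independent copy of $Y$, define for $1\le u\le D$
\[
\delta_{j,u}:=\log\Big(p_j\cdot\PP_{Y'}\big(Y'\equiv Y\bmod m_jp_j^u\ \big|\ Y'\equiv Y\bmod m_jp_j^{u-1}\big)\Big).
\]
This is a function of $Y$ and $(t_i)_{i>j}$, so it does not depend on $t_j$. For each fixed $t$, the chain rule gives
\[
\sum_j\sum_{u>t_j}\E_Y\delta_{j,u}=\log(q/q_0)-H(Y\mid Y\bmod q_0)\le L-H(Y)\le\eta L .
\]
Each digit has $p_j$ possible values, so $\PP_Y(\delta_{j,u}<-z)\le e^{-z}$ for $z\ge0$. Hence the positive part satisfies $\E_Y\delta_{j,u}^+\le\E_Y\delta_{j,u}+1$. There are at most $2L/\log y$ pairs $(j,u)$. Averaging over $t$, we obtain
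\begin{equation}\label{eq:Delta}
\sum_j\Delta_j\le2\eta L\qquad\text{where}\qquad\Delta_j:=\E\sum_{u=1}^D\min(u/T,1)\,\delta_{j,u}^+ .
\end{equation}

Call $j$ \emph{bad} if $\sum_{t_j<u\le t_j+v}\delta_{j,u}>\frac v8\log p_j$ for some $1\le v\le D-t_j$. We bound the probability of this by the usual covering proof of the maximal inequality. Fix $Y$ and all $t_i$ with $i\ne j$. Fewer than $\gamma T$ values of $t_j$ satisfy $t_j+1<\gamma T$. Among the other values, take the least one $t'$ that makes $j$ bad, and a witnessing interval $(t',t'+v]$. Repeat with the least such value that is at least $t'+v$, and so on. This gives disjoint intervals of integers $u\ge\gamma T$, whose union contains $t_j+1$ for all the remaining bad values. Their total length is at most
\[
\frac{8}{\log p_j}\sum_{u\ge\gamma T}\delta_{j,u}^+\le\frac{8}{\gamma\log p_j}\sum_{u}\min(u/T,1)\,\delta_{j,u}^+ .
\]
Thus $\PP(j\text{ bad})\le\gamma+8\Delta_j/(\gamma T\log p_j)$. Since $T\ge\varepsilon D$, \eqref{eq:Delta} yields
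\begin{equation}\label{eq:bad}
\sum_j\PP(j\text{ bad})\log q_j\le\gamma L+\frac{16\eta L}{\gamma\varepsilon}=2\gamma L .
\end{equation}

\medskip\noindent\textbf{Step 2: making most symbols uniform.}
Fix $k:=\lceil y^{1/5}\rceil$ disjoint sets, each consisting of $\lceil y^{1/4}\rceil$ primes up to $\sqrt y$. Let $\lambda_1$ be the product of one uniformly random prime from each set. Then $\lambda_1\mid P(y)$ and $\lambda_1\le e^{L/2}$.

We check \eqref{eq:spread} for $p=p_j$ and $1\le v\le D$. Let $k':=\lfloor2v\log p/\log y\rfloor$, so that $1\le k'\le k$ and $k'\ge v\log p/\log y$. The possible products of the first $k'$ factors of $\lambda_1$ are distinct positive integers up to $p^v$, and the other factors are invertible modulo $p$. So each class modulo $p^v$ has probability at most $y^{-k'/4}\le p^{-v/4}$.

Take independent copies $\lambda_i$ of $\lambda_1$ and $Y_i$ of $Y$, and put $V:=\sum_{i=1}^{24}\lambda_iY_i$. Fix $j$, and condition on $t$ and on every $Y_i\bmod m_jp_j^{t_j}$. Then we can write $Y_i\equiv a_i+p_j^{t_j}Z_i\pmod{q_j}$, with $a_i$ fixed and with independent $Z_i\in\Z/p_j^{D-t_j}\Z$. By the definition of $\delta_{j,u}$, the point $Z_i$ is heavy for its conditional law exactly when $j$ is bad for $Y_i$. So Lemma~\ref{lem:local} applies, and its $\beta_i$ have expectation $\PP(j\text{ bad})$.

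Let $\theta_j$ be the total variation distance between the law of $V\bmod q_j$ given $(t,\lambda,V\bmod m_jp_j^{t_j})$ and the uniform law on the residues modulo $q_j$ that are congruent to $V$ modulo $p_j^{t_j}$. This conditioning is coarser than conditioning on $t$, $\lambda$ and every $Y_i\bmod m_jp_j^{t_j}$. By convexity and Lemma~\ref{lem:local}, $\E\theta_j\le24\,\PP(j\text{ bad})+1/p_j$. With \eqref{eq:bad}, this gives
\begin{equation}\label{eq:theta}
\sum_j\E\theta_j\log q_j\le49\gamma L .
\end{equation}
We fix values of $t$ and $\lambda$, and a value $r_0$ of $V\bmod q_0$, such that \eqref{eq:theta} holds conditionally on them. We keep this conditioning from now on.

\medskip\noindent\textbf{Step 3: coupling.}
Let $C_j\subseteq\Z/q_j\Z$ be the class of $r_0$ modulo $p_j^{t_j}$. For $j=1,2,\dots$ in turn, couple the law of $V\bmod q_j$ given $V\bmod q_1\cdots q_{j-1}$ optimally with a uniform element $\zeta_j\in C_j$, using fresh randomness each time. Each $\zeta_j$ is uniform given everything generated before step $j$. So $\zeta=(\zeta_j)_j$ is uniform on $\prod_jC_j$, and $\PP(V\not\equiv \zeta_j\bmod q_j)=\E\theta_j$.

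Put $r:=2r_0$, and let $N\equiv r\pmod{q_0}$. Then $N-\zeta$ is also uniform on $\prod_jC_j$. Hence there is a random variable $V'$ such that $(V',N-\zeta)$ has the same law as $(V,\zeta)$. It follows that $\PP(V+V'\not\equiv N\bmod q_j)\le2\E\theta_j$. By \eqref{eq:theta}, for some outcome the moduli $q_j$ that do not divide $N-V-V'$ have weight at most $98\gamma L\le\varepsilon L$.

We take $S:=V+V'$. It is at most $48e^{3L/2}\le e^{2L}$, and it is a sum of $O_\varepsilon(\rho(y,L))$ divisors of $P(y)^4$.
\end{proof}

\section{From Congruences to Exact Sums}

In this section, we first iterate Theorem~\ref{thm:cover} to represent integers of large depth exactly. We then show how to reach a large depth cheaply.

\subsection{Short Integers}

\begin{proposition}\label{prop:short}
For large $y$, every integer $0\le N\le e^y$ lies in $\Sigma_s(R(y))$ with $s\lesssim\log y\cdot\log\log y$.
\end{proposition}
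\begin{proof}
Put $N_0:=N$ and $u_i:=\log N_i$. As long as $N_i$ exceeds a large absolute constant, we proceed as follows. Choose a product $q$ of distinct primes in $(u_i/3,u_i]$ with $u_i/4\le\log q\le u_i/3$. Apply Theorem~\ref{thm:cover} with $\varepsilon=1/2$, $D=1$, and $y_i:=\min(y,u_i^2/16)$ in place of $y$. Its hypotheses hold because $u_i\le y_i\le u_i^2/16$. We obtain a sum $S_i\le e^{2u_i/3}\le N_i$ of divisors of $P(y)^4$ such that $W_i:=\gcd(N_i-S_i,q)\ge e^{u_i/8}$. Put $N_{i+1}:=(N_i-S_i)/W_i$, so that $u_{i+1}\le7u_i/8$.

The process ends after $k=O(\log y)$ steps with $N_k=O(1)$, which we write as a sum of ones. Then
\[
N=S_0+W_0S_1+\dots+W_0\cdots W_{k-2}S_{k-1}+W_0\cdots W_{k-1}N_k .
\]
Since $(7/8)^9<1/3$, each prime lies in at most nine of the intervals $(u_i/3,u_i]$. So $\prod_iW_i$ divides $P(y)^9$, and all summands divide $R(y)$.

If $y_i=y$, then step $i$ uses $O((\log y)/(i+1))$ summands, because $u_i\le(7/8)^iy$. Otherwise it uses $O(1)$ summands. Summing over $i$ proves the bound.
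\end{proof}

\subsection{Clearing Denominators}

\begin{proposition}\label{prop:clear}
Let $u$ be large and let $y\ge u$. Suppose that $R(y)\mid Q$, that $\log Q\le100y$, that no prime divides $Q$ more than $13$ times, and that every prime factor of $Q$ is at most $\exp(u^{1/6})$. Then every integer of depth at least $u$ in $Q$ lies in $\Sigma_s(Q)$, with
\[
s\lesssim\log y\cdot\big(\log(2y/u)+\log\log y\big).
\]
\end{proposition}
\begin{proof}
We repeatedly shrink the pair $(N,Q)$. Writing $z:=(\log Q)/100$ for the current $Q$, we maintain that $R(z)\mid Q$ and that $N$ has depth at least $u$ in $Q$. This holds at the start, and always $z\le y$. If $N=0$ we are done. Otherwise $\log Q\ge u$, so $z\ge u/100$, and every prime $p\mid Q$ has $\log p\le z^{1/5}$.

\medskip\noindent\textbf{Case 1: $N\le\sqrt Q$.}
Then $N$ has depth at least $50z\ge\log R(z)$. We apply Lemma~\ref{lem:depth}(2) at most $101$ times, with $M=R(z)$ and $w=z$. By Proposition~\ref{prop:short}, this represents $N$ by $O(\log y\cdot\log\log y)$ divisors of $Q$, and we stop.

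\medskip\noindent\textbf{Case 2: $N>\sqrt Q$.}
The distinct primes $p>z$ dividing $Q$ have weight at least $(100z-14z)/13>z$. Choose a product $q$ of some of them with $z/2\le\log q\le z$. Theorem~\ref{thm:cover}, with $\varepsilon=1/2$, $D=1$ and $z$ in place of $y$, gives a sum $S\le e^{2z}<N$ of $O(\log y)$ divisors of $R(z)$ with $W:=\gcd(N-S,q)\ge e^{z/4}$. Replace $(N,Q)$ by $((N-S)/W,Q/W)$. The depth does not decrease, and $R(z)$ still divides the new $Q$. A representation for the new pair gives one for the old pair, after multiplying by $W$ and adding $S$.

\medskip
Each use of Case 2 multiplies $\log Q$ by at most $1-1/400$. Hence it is used $O(\log(2y/u))$ times.
\end{proof}

\subsection{Approximating the Leading Digits}\label{sec:leading}

Let $K$ be large and put $B:=K^{200}$. Define $j_1:=1000$ and $j_{i+1}:=\lceil1.05j_i\rceil$, so that $j_{i+1}\le1.06j_i$. Let $I=O(\log K)$ be the last index with $j_I\le K$, and put $\ell_i:=B^{-8.25j_i}$.

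\begin{proposition}\label{prop:leading}
There are a squarefree integer $G$, real numbers $c_i\in[0,B^{-7j_i}]$, and integers $s_i$ for $1\le i\le I$, with the following properties.
\begin{enumerate}
\item All prime factors of $G$ lie in $(B,2B]$, and $\log G\le K(\log K)^3$.
\item $\sum_is_i\lesssim\log K\cdot\log\log K$.
\item For each $i$ and each real $\alpha\in[c_i,c_i+\ell_i]$, there is a sum $\sigma$ of $s_i$ reciprocals of divisors of $G$ with $0\le\alpha-\sigma\le\ell_{i+1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $g_i:=\lceil4K/j_i\rceil$ and $s_i:=\lceil6\log B/\log g_i\rceil$. Then $4\le g_i\le K$ and $\log g_i\gtrsim I-i+1$, which gives (2).

For each $i$, take $s_i$ arrays with $8j_i$ rows and $g_i$ columns. Fill all entries with independent uniformly random primes in $(B,2B]$, and let $G$ be the product of all entries. There are $O(K\log K\cdot\log\log K)$ entries. So with probability $1-o(1)$ they are distinct, and then (1) holds. It remains to show that (3) holds for each $i$ with probability at least $1-2B^{-j_i}$. We fix $i$ and drop it from the notation.

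\medskip\noindent\textbf{Step 1: Fourier decay.}
For an array $(b_{a,v})$, let $\mu$ be the law of
\[
x_v:=\prod_{a=1}^{8j}\frac{B}{b_{a,v_a}}\in[2^{-8j},1],
\]
where $v$ is uniform in $\{1,\dots,g\}^{8j}$. We claim that, in expectation over the array,
\begin{equation}\label{eq:decay}
\E|\widehat\mu(\xi)|^2\le2g^{-2j}\qquad\text{for }B^{j/10}\le|\xi|\le B^j .
\end{equation}
The left side is the average over $v,v'$ of $\E\,e(\xi(x_v-x_{v'}))$. The proportion of pairs $v,v'$ that agree in more than $6j$ rows is at most $2^{8j}g^{-6j}\le g^{-2j}$.

Consider any other pair. Put $k:=\lfloor\log|\xi|/(1.2\log B)\rfloor$, so that $j/13\le k\le j$ and $B^{1.2k}\le|\xi|\le B^{1.3k}$. Choose $2k$ rows $a$ with $v_a\ne v'_a$, and condition on all entries except the $b_{a,v_a}$ in those rows. Then $x_{v'}$ is fixed and $x_v=\omega XX'$. Here $\omega\in[2^{-8j},1]$ is fixed, and $X,X'$ are independent, each equal to $B^k$ divided by a product of $k$ random primes.

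Distinct values of $X$ differ by at least $(4B)^{-k}$. Each has probability at most $k!/B^{0.99k}\le B^{-0.98k}$. Moreover, $|\xi|\omega\ge B^{1.2k}2^{-104k}>(4B)^k$. So Fact~\ref{fact:dls} gives
\[
|\E\,e(\xi\omega XX')|\lesssim B^{0.65k-0.98k}\le B^{-j/40}=K^{-5j}.
\]
For large $K$ the left side is therefore at most $g^{-2j}$, which proves \eqref{eq:decay}.

Let $\nu$ be the convolution of the measures $\mu$ of the $s$ arrays. By \eqref{eq:decay} we have $\E|\widehat\mu(\xi)|\le g^{-j/2}$, so $\E|\widehat\nu(\xi)|\le B^{-3j}$ in the same range, by independence. By Markov's inequality, with probability at least $1-2B^{-j}$,
\begin{equation}\label{eq:L1}
\int_{B^{j/10}\le|\xi|\le B^j}|\widehat\nu(\xi)|\,d\xi\le B^{-j}.
\end{equation}

\medskip\noindent\textbf{Step 2: a well-covered interval.}
Assume \eqref{eq:L1}. With $\varphi$ as in Fact~\ref{fact:selberg}, let
\[
f(x):=\int B^j\varphi\big(B^j(x-z)\big)\,d\nu(z).
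\]
If $f(x)>0$, then $x$ is within $B^{-j}$ of the support of $\nu$, which lies in $[0,s]$. Since $\int f=1$, there is $x_0\in[-B^{-j},s+1]$ with $f(x_0)\ge1/(s+2)$. By Fourier inversion and \eqref{eq:L1},
\[
|f(x)-f(x_0)|\le2\pi B^{j/5}|x-x_0|+2B^{-j}.
\]
As $s=O(\log B)$, it follows that $f>0$ on $[x_0,x_0+B^{-j/4}]$.

Put $c:=(x_0+B^{-j})B^{-8j}$, which lies in $[0,B^{-7j}]$. If $\alpha\in[c,c+B^{-8.25j}]$, then $f(\alpha B^{8j}-B^{-j})>0$. So some $z$ in the support of $\nu$ satisfies
\[
0\le\alpha-zB^{-8j}\le2B^{-9j}\le\ell_{i+1}.
\]
Finally, $zB^{-8j}$ is a sum of $s$ reciprocals of divisors of $G$.
\end{proof}

\section{Proof of Main Results}

\subsection{The Minimal Order}

We begin with the construction.

\begin{proof}[Proof of Theorem~\ref{thm:min}(1)]
Let $K$ be large, and use the notation of Section~\ref{sec:leading}. Put $y:=K(\log K)^3$ and $Q:=R(y)G$, so that $12y\le\log Q\le15y$. We show that $h^*(Q)\lesssim\log K\cdot\log\log K$. Lemma~\ref{lem:distinct} then gives a practical number $m=2^tQ$, with $t=O(\log\log K)$, that satisfies the same bound. Since $\log\log m\sim\log K$, this suffices.

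Let $0\le N<Q$. We subtract divisors of $Q$ from $N$, and write $\alpha$ for the current value of $N/Q$. Put $C_i:=c_i+\dots+c_I\le2B^{-7j_i}$ and $C_{I+1}:=0$.

\medskip\noindent\textbf{Step 1: entering an interval $[C_i,C_i+\ell_i]$.}
By Lemma~\ref{lem:depth}(1), subtracting $O(\log K)$ divisors gives $\alpha\le B^{-10j_1}$. If now $\alpha\le2B^{-7j_I}$, we go directly to Step 3.

Otherwise, let $i$ be the least index with $2B^{-7j_i}\le\alpha$. Then $2\le i\le I$ and $\alpha\ge C_i$. By minimality, $u:=\log(1/\alpha)$ satisfies
\[
6j_i\log B\le u\le7j_i\log B\le y .
\]
The integer $\lfloor(\alpha-C_i)Q\rfloor$ has depth at least $u$. We apply Lemma~\ref{lem:depth}(2) to it $30$ times, with $w=u/14$ and $M=R(w)$. This is allowed by Proposition~\ref{prop:short}, since $\log M\le u$ and $2B\le e^{w/2}$. It uses $O(\log K\cdot\log\log K)$ divisors. After subtracting the same divisors from $N$, we have
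\[
0\le\alpha-C_i\le e^{-u-15u/14}+1/Q\le e^{-2u}\le\ell_i .
\]

\medskip\noindent\textbf{Step 2: removing the leading digits.}
If $\alpha\in[C_i,C_i+\ell_i]$, then $\alpha-C_{i+1}\in[c_i,c_i+\ell_i]$. By Proposition~\ref{prop:leading}, subtracting $s_i$ divisors of the form $Q/d$ with $d\mid G$ moves $\alpha$ into $[C_{i+1},C_{i+1}+\ell_{i+1}]$. We repeat this until $\alpha\in[0,\ell_{I+1}]$, using $O(\log K\cdot\log\log K)$ divisors in all.

\medskip\noindent\textbf{Step 3: finishing exactly.}
Since $j_I\ge K/2$, the remainder now has depth at least $K$. The prime factors of $Q$ are at most $2B\le\exp(K^{1/6})$, and $G$ is squarefree and coprime to $R(y)$. So Proposition~\ref{prop:clear} applies with $u=K$. As $y/K=(\log K)^3$, it represents the remainder by $O(\log K\cdot\log\log K)$ divisors of $Q$.
\end{proof}

For the lower bound, we apply the counting argument behind \eqref{eq:count} at every scale.

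\begin{proof}[Proof of Theorem~\ref{thm:min}(2)]
Put $y:=\log m$ and $h:=h(m)$. We may assume that $h\le(\log y)^2$. Let $J:=\lfloor\frac12\log_2y\rfloor$. For $0\le k\le J$, let $u_k:=2^{-k}y\ge\sqrt y$, and let $\tau_k$ be the number of divisors of $m$ up to $e^{u_k}$.

We first bound $\tau_k$ by Rankin's method. With $\sigma:=4(k+1)/\log y$,
\[
\log\tau_k\le\sigma u_k-\sum_{p\mid m}\log(1-p^{-\sigma}).
\]
The primes up to $y^{1/4}$ contribute $O(y^{1/4}\log\log y)$. There are at most $4y/\log y$ other primes dividing $m$, and each contributes at most $2e^{-k-1}$. Hence
\begin{equation}\label{eq:rankin}
\log\tau_k\lesssim(k+1)u_k/\log y .
\end{equation}

For each $1\le N\le m$, fix a representation $N/m=\sum1/d$ with at most $h$ divisors $d$ of $m$. Assign each $d$ to the largest $k\le J$ with $\log d\le u_k$, and let $n_k$ be the number of terms assigned to $k$. There are at most $(h+1)^{J+1}$ vectors $(n_0,\dots,n_J)$. So one vector is shared by at least $m\exp(-O((\log y)^2))$ values of $N$, and we consider only these.

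Fix $0\le i\le J$ and delete the terms with $\log d>u_i$. This decreases $N$ by at most $hme^{-u_i}$, so each truncated sum arises from at most $2hme^{-u_i}$ values of $N$. Thus there are at least $e^{u_i/2}$ truncated sums. On the other hand, there are at most $\prod_{k\ge i}\tau_k^{n_k}$. By \eqref{eq:rankin},
\[
\sum_{k\ge i}n_k\,2^{i-k}\,\frac{k+1}{i+1}\gtrsim\frac{\log y}{i+1}.
\]
We sum over $i$. Since $(k+1)/(i+1)\le k-i+1$, the total coefficient of each $n_k$ is at most $4$. Therefore $h\gtrsim\log y\cdot\log J$, as required.
\end{proof}

\subsection{Factorials}\label{sec:fact}

Let $n$ be large, and put $y:=n/100$, $t:=\lceil\log n\rceil$ and $Q:=n!/2^t$. For each power of two $z\in[n^{0.9},n^{0.95}]$, define a \emph{block}
\[
q:=\Big(\prod_{z<p\le2z}p\Big)^D,
\]
where $D$ is the largest integer with $\log q\le y$. Then $y/2\le\log q\le y$ and $D\le n/(50z)$. So each block satisfies the hypotheses of Theorem~\ref{thm:cover}. The blocks are pairwise coprime, and there are at least $(\log n)/20$ of them. Each $p\in(z,2z]$ divides $n!$ at least $\lfloor n/(2z)\rfloor\ge D+13$ times. It follows that $R(y)$ times the product of all the blocks divides $Q$.

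Let $k_*$ be the largest integer with $4\cdot10^{k_*}\le(\log n)/20$. For $1\le k\le k_*$, put $w_k:=10^ky$, and let $M_k$ be $R(y)$ times the product of the first $4\cdot10^k$ blocks. Then $M_k\mid Q$ and $\log M_k\le6w_k$. The next proposition shows that the factor $\log\log y$ in Proposition~\ref{prop:short} becomes negligible for longer integers.

\begin{proposition}\label{prop:long}
For $1\le k\le k_*$, every integer $0\le N\le e^{w_k}$ lies in $\Sigma_{s_k}(M_k)$, where
\[
s_k\lesssim10^k\log n+2^k\log n\cdot\log\log n .
\]
\end{proposition}
\begin{proof}
For $k=1$, we have $M_1/R(y)\ge e^{20y}$. So the claim follows from Proposition~\ref{prop:short} and $21$ applications of Lemma~\ref{lem:depth}(2) in $M_1$, with $M=R(y)$ and $w=y$. It remains to prove that, for $k\ge2$, we can take
\begin{equation}\label{eq:rec}
s_k=2s_{k-1}+O(10^k\log n).
\end{equation}

We may assume that $\log N>w_{k-1}\ge10y$. The blocks in $M_k/M_{k-1}$ have weight at least $w_k$. Choose some of them, $q^{(1)},\dots,q^{(a)}$, with weight $w\in[\log N-4y,\log N-3y]$. Apply Theorem~\ref{thm:cover} with $\varepsilon=1/20$ to each, obtaining $q_0^{(i)}$ and $r^{(i)}$. Put
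\[
A_i:=\prod_{i'<i}q^{(i')}\prod_{i'>i}q_0^{(i')},
\]
which is coprime to $q^{(i)}$. By the Chinese remainder theorem, there is an integer $0\le N_0<\prod_iq_0^{(i)}$ with
\begin{equation}\label{eq:N0}
N-N_0\equiv A_ir^{(i)}\pmod{q_0^{(i)}}\qquad\text{for all }i.
\end{equation}
Note that $N_0\le e^{w/20}\le e^{w_{k-1}}$.

We now choose $S_1,\dots,S_a$ in order. Put $N^{(i)}:=N-N_0-\sum_{i'<i}A_{i'}S_{i'}$. For $i'<i$, the number $A_{i'}$ is divisible by $q_0^{(i)}$. So by \eqref{eq:N0}, the residue $A_i^{-1}N^{(i)}\bmod q^{(i)}$ is congruent to $r^{(i)}$ modulo $q_0^{(i)}$. Theorem~\ref{thm:cover} therefore gives a sum $S_i\le e^{2y}$ of $O(\log n)$ divisors of $R(y)$ such that
\[
W_i:=\gcd\big(N^{(i)}-A_iS_i,\ q^{(i)}\big)\qquad\text{satisfies}\qquad\log W_i\ge\tfrac{19}{20}\log q^{(i)} .
\]
For $i'>i$, the number $A_{i'}$ is divisible by $q^{(i)}$. Hence $W:=\prod_iW_i$ divides $N^{(a+1)}$, and we can write
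\[
N=N_0+\sum_{i=1}^aA_iS_i+WN_1
\]
with $N_1$ an integer. We have $N_1\ge0$, because $N_0+\sum_iA_iS_i\le e^w+ae^{w+2y}\le N$. Also,
\[
N_1\le N/W\le e^{w/20+4y}\le e^{w_{k-1}}.
\]
So both $N_0$ and $N_1$ lie in $\Sigma_{s_{k-1}}(M_{k-1})$. Since $W$ and all the $A_i$ divide $M_k/M_{k-1}$, every resulting summand divides $M_k$. As $a\le4\cdot10^k$, this proves \eqref{eq:rec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fact}]
The lower bound follows from \eqref{eq:count}. For the upper bound, by Lemma~\ref{lem:distinct} it suffices to show that $h^*(Q)\lesssim(\log n)^2$. Let $0\le N<Q$. We raise its depth in $Q$ in three steps.

\medskip\noindent\textbf{Step 1: reaching depth $u_*:=\exp(\sqrt{\log n})$.}
By Lemma~\ref{lem:depth}(1), $O(\log n)$ divisors raise the depth to at least $28\log n$. While the depth $u$ is less than $u_*$, apply Lemma~\ref{lem:depth}(2) with $w=u/14$ and $M=R(w)$, noting that $n\le e^{w/2}$. Each application multiplies the depth by at least $29/28$. By Proposition~\ref{prop:short}, it uses $O(\sqrt{\log n}\cdot\log\log n)$ divisors. The total is $O(\log n\cdot\log\log n)$.

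\medskip\noindent\textbf{Step 2: reaching depth $6w_1$.}
Put $d:=Q/R(y)$. The integer $\lfloor N/d\rfloor$ has depth at least $u_*$ in $R(y)$, and $y\le\exp(u_*^{1/6})$. By Proposition~\ref{prop:clear}, it is a sum of $O((\log n)^2)$ divisors of $R(y)$. Subtracting $d\lfloor N/d\rfloor$ raises the depth of $N$ to at least $\log R(y)$. Then $O(1)$ applications of Lemma~\ref{lem:depth}(2), with $M=R(y)$ and $w=y$, raise it to at least $6w_1$. These use $O(\log n\cdot\log\log n)$ more divisors.

\medskip\noindent\textbf{Step 3: the remaining digits.}
Suppose that the depth is at least $6w_k\ge\log M_k$. By Proposition~\ref{prop:long}, we may apply Lemma~\ref{lem:depth}(2) with $M=M_k$ and $w=w_k$. If $k<k_*$, then $108$ applications raise the depth to at least $6w_{k+1}$. If $k=k_*$, then $w_k\asymp n\log n\asymp\log Q$, so $O(1)$ applications reduce $N$ to zero. Since $10^{k_*}\le\log n$, the number of divisors used in this step is
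\[
\lesssim\sum_{k\le k_*}s_k\lesssim(\log n)^2+(\log n)^{1+\log2/\log10}\log\log n\lesssim(\log n)^2 .\qedhere
\]
\end{proof}

\end{document}
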